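\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=2.3cm,right=2.3cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\title[Sharp spectral non-concentration]{Sharp non-concentration at the top of the spectrum on graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the inequality
\[
  \mu([\rho-\theta,\rho])\leq C\min\bigl\{(\gamma+\theta)^{1/2},\ \gamma^{-1}\theta^{2/3}\bigr\},
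  \qquad 0<\theta\leq1,
\]
where \(\mu\) is the expected spectral measure of the simple random walk on an infinite unimodular random graph, \(\rho=1-\gamma\) is the spectral radius, and \(C\) depends only on the maximal degree. We first prove the inequality by a ground-state transformation and a comparison of Green functions. Its right-hand side is \(O(\theta^{2/9})\) uniformly in \(\gamma\). Next, we prove a version for finite graphs. It shows that the second eigenvalue of a connected regular graph with \(n\) vertices and bounded degree has multiplicity \(O(n(\log\log n/\log n)^{4/5})\); the exponent known before was \(1/5\). Finally, we construct \(8\)-regular graphs for which the inequality is sharp. In particular, the optimal exponent of \(\theta\) is \(2/9\) in general and \(2/3\) in the presence of a spectral gap.
\end{abstract}
\maketitle

\section{Introduction}

We are interested in bounds of the form
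\begin{equation}\label{eq:problem}
  \mu([\rho-\theta,\rho])\leq C\theta^{a},\qquad 0<\theta\leq1,
\end{equation}
for the spectral measure \(\mu\) of a graph near the top \(\rho\) of its nontrivial spectrum. All graphs are simple and connected, have at least two vertices, and have degrees at most \(D\). The operator in question is the normalized adjacency operator
\[
  (Af)(x)=\sum_{y\sim x}\frac{f(y)}{\sqrt{\deg(x)\deg(y)}},\qquad f\in\ell^2(V),
\]
where \(V\) is the vertex set. It is conjugate to the transition operator of the simple random walk. On a \(d\)-regular graph it is the adjacency operator divided by \(d\). We work in two settings.
\begin{enumerate}[leftmargin=2.6em,itemsep=2pt]
\item[(I)] The graph is an infinite unimodular random graph with root \(o\), and \(\rho\) is the essential supremum of \(\|A\|\).
\item[(F)] The graph is finite with \(n\) vertices, the root \(o\) is uniformly distributed, and \(\rho\) is the second largest eigenvalue of \(A\).
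\end{enumerate}
In both settings we put
\[
  \mu(\cdot)=\EE\langle\delta_o,\mathbf 1_{(\cdot)}(A)\delta_o\rangle,\qquad \gamma=1-\rho .
\]
In (F), \(n\mu\) counts the eigenvalues of \(A\), so \(n\mu(\{\rho\})\) is the multiplicity of the second eigenvalue.

If \(\rho=1\), then \eqref{eq:problem} holds with \(a=1/2\), and the graph \(\mathbb Z\) shows that this exponent is optimal. The problem is different when \(\rho<1\). The top of the spectrum can then be produced by many small regions which trap the walk and barely interact. One has to decide how weak their interaction can be, given their density.

\subsection{Literature review}

The subject began with the work of Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} on equiangular lines. They proved that the second eigenvalue of the unnormalized adjacency matrix of a connected graph of bounded degree has multiplicity \(O(n/\log\log n)\). Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ} found graphs for which this multiplicity is of order at least \(\sqrt{n/\log n}\). They also found irregular graphs with order \(n/\log\log n\) adjacency eigenvalues within \(O(1/\log n)\) of the second one. So a power law such as \eqref{eq:problem} requires regularity or normalization.

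For the operator \(A\), and hence for all regular graphs, McKenzie, Rasmussen and Srivastava \cite{MRS} obtained the multiplicity bound
\begin{equation}\label{eq:MRS}
  n\mu(\{\rho\})\leq C\,\frac{n(\log\log n)^{O(1)}}{(\log n)^{1/5}} .
\end{equation}
Their proof estimates the support of a closed random walk. It also counts the eigenvalues in a window of length about \(1/\log n\), so it corresponds to \(a=1/5\) in \eqref{eq:problem}. Whether this exponent is optimal was left open.

Fraczyk, Hayes, Sudan and Zhao \cite{FHSZ} took up the problem for unimodular random graphs. They proved \(\mu([\rho-\theta,\rho])\leq C/\log(1/\theta)\) in general \cite[Theorem~2.3]{FHSZ}. For finite and infinite expanders they obtained a power law whose exponent tends to zero with the expansion constant \cite[Theorems~2.2 and~2.4]{FHSZ}. For infinite \(d\)-regular graphs with \(\rho<1\) they proved \eqref{eq:problem} for every
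\begin{equation}\label{eq:FHSZ}
  a<\frac{\log d}{\log(d\rho)}-1
\end{equation}
\cite[Theorem~2.5]{FHSZ}; this exponent tends to zero as \(\rho\to1\). In \cite[Remark~1.5]{FHSZ} they pose the problem of improving the quantitative dependence in such bounds.

Similar tools appear in a different problem. Ji and Sheng \cite{JS} recently studied Hardy--Sobolev--Maz'ya inequalities on \(\mathbb Z^N\), where one also works at the edge of the spectrum of a Schr\"odinger operator on a graph. They construct a positive supersolution by constrained minimization, estimate its decay, and apply the ground-state transformation (for which see \cite{KPP}). Following Benguria, Frank and Loss \cite{BFL}, they also turn a pointwise comparison of Green functions into a sharp global inequality by duality. Here we study \eqref{eq:problem} and determine the optimal exponents.

\subsection{Main results}

We begin with infinite graphs.

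\begin{theorem}\label{thm:infinite}
In setting \textup{(I)}, for every \(0<\theta\leq1\),
\begin{equation}\label{eq:main}
  \mu([\rho-\theta,\rho])\leq C\min\bigl\{(\gamma+\theta)^{1/2},\ \gamma^{-1}\theta^{2/3}\bigr\},
\end{equation}
where \(C=C(D)\) and the second entry is infinite if \(\gamma=0\). In particular, \(\mu([\rho-\theta,\rho])\leq C\theta^{2/9}\).
\end{theorem}

On a finite graph the same bound holds down to a scale determined by
\[
  \omega_n:=\frac{\log\log n}{\log n}.
\]

\begin{theorem}\label{thm:finite}
In setting \textup{(F)}, for every \(n\geq3\) and \(0\leq\theta\leq1\),
\begin{equation}\label{eq:finite}
  \mu([\rho-\theta,\rho])\leq C\min\bigl\{(\gamma+\theta)^{1/2},\ \gamma^{-1}(\theta+\gamma\omega_n^2)^{2/3}\bigr\},
\end{equation}
where \(C=C(D)\). In particular, \(\mu([\rho-\theta,\rho])\leq C(\theta^{2/9}+\omega_n^{4/5})\).
\end{theorem}

The case \(\theta=0\) improves \eqref{eq:MRS}.

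\begin{corollary}\label{cor:multiplicity}
On a connected graph with \(n\geq3\) vertices and degrees at most \(D\), the second eigenvalue \(1-\gamma\) of \(A\) has multiplicity at most
\[
  C(D)\,n\min\left\{\Bigl(\frac{\log\log n}{\log n}\Bigr)^{4/5},\
  \gamma^{-1/3}\Bigl(\frac{\log\log n}{\log n}\Bigr)^{4/3}\right\}.
\]
\end{corollary}

Our last theorem shows that \eqref{eq:main} is sharp.

\begin{theorem}\label{thm:sharp}
There are absolute constants \(c_0,C_0>0\) with the following property. Let \(0<\theta\leq\gamma_0\leq c_0\). Then there is an infinite \(8\)-regular unimodular random graph, and there are arbitrarily large finite \(8\)-regular graphs, such that
\[
  \gamma_0\leq\gamma\leq C_0\gamma_0
  \qquad\text{and}\qquad
  \mu([\rho-\theta,\rho])\geq c_0\min\bigl\{\gamma_0^{1/2},\ \gamma_0^{-1}\theta^{2/3+C_0\gamma_0}\bigr\}.
\]
\end{theorem}

For \(e^{-1/\gamma_0}\leq\theta\leq\gamma_0\), this matches \eqref{eq:main} up to a constant factor. The choice \(\gamma_0=\theta^{4/9}\) shows that \(2/9\) is the largest exponent for which \eqref{eq:problem} holds with \(C=C(D)\). Fixing a small \(\gamma_0\) and letting \(\theta\to0\) shows that \(2/3\) is the largest exponent, independent of the gap, for which \eqref{eq:problem} holds when \(C\) may also depend on a lower bound for \(\gamma\). Note that the uniform exponent is smaller than the value \(1/2\) suggested by \(\mathbb Z\).

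\begin{remark}
Two questions are not settled here. Theorem~\ref{thm:sharp} concerns eigenvalues in a window, and it does not show that Corollary~\ref{cor:multiplicity} is sharp for exact multiplicities. Also, for a fixed pair \((d,\rho)\) the best exponent can exceed \(2/3\). The bound \eqref{eq:FHSZ} gives more than \(2/3\) exactly when \(d\rho<d^{3/5}\), which requires \(d>1000\).
\end{remark}

\subsection{Difficulties and ideas of the proof}

There are three tasks:
\begin{enumerate}[label=(\Alph*),leftmargin=2.4em,itemsep=2pt]
\item to bound the interaction between trapping regions from below;
\item to recover positivity of the Green function on a finite graph;
\item to build graphs on which the interaction is as weak as (A) allows.
\end{enumerate}

For (A), let \(G\) be the Green function at the spectral parameter \(\rho+\theta\). We choose a random set \(S\) of poles and consider the envelope
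\[
  u=\sup_{s\in S}G(\cdot,s).
\]
Each \(G(\cdot,s)\) is a supersolution, and \(u\) fails to be one only on the interfaces between the Voronoi cells of the poles. Since \(\rho+\theta<1\), pairing with the constant function shows that the total defect is at least a constant times \(\gamma\,\EE u(o)\). The key step is an upper bound for the same defect. We make the ground-state transformation with \(G(\cdot,t)\). It turns \(G(\cdot,s)\) into a current whose flux through the interface of \(s\) and \(t\) is at most \(G(s,t)\); see Lemma~\ref{lem:flux}. This is a discrete form of Herring's surface formula for tunnelling amplitudes \cite{Herring}. Squaring and summing over the pairs of poles gives
\[
  \gamma\,\EE G(o,o)\leq C+C\Bigl(\gamma\,\EE\sum_xG(o,x)^2\Bigr)^{1/4}.
\]
Both expectations are integrals against \(\mu\), and \eqref{eq:main} follows.

In (B), the parameter \(\rho+\theta\) lies below the eigenvalue \(1\), so \(G\) changes sign. As in the construction of the supersolution in \cite[Section~3.2]{JS}, we solve a constrained minimization problem and then estimate the decay of the minimizer. No asymptotic expansion is available on a general graph, and we prove an \(\ell^p\) bound with \(p<2\) instead. It shows that the negative part of \(G\) is negligible once \(\theta\) is a large multiple of \(\gamma\omega_n^2\).

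For (C), we attach long paths to a well separated subset of a regular tree. Each path traps the walk. We estimate their interaction with a positive test function, and we pass to finite graphs by random lifts.

Section~\ref{sec:prelim} contains the notation and two estimates for level sets. Theorem~\ref{thm:infinite} is proved in Section~\ref{sec:infinite}, Theorem~\ref{thm:finite} and Corollary~\ref{cor:multiplicity} in Section~\ref{sec:finite}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}. Our conventions are these:
\begin{itemize}[leftmargin=1.6em,itemsep=0pt,topsep=3pt]
\item \(c\) and \(C\) are positive constants that depend only on \(D\), and they may change between occurrences;
\item \(\|\cdot\|\) and \(\langle\cdot,\cdot\rangle\) refer to \(\ell^2(V)\) with the counting measure;
\item \(f_\pm=\max\{\pm f,0\}\), and \(\delta_s\) is the indicator function of the vertex \(s\).
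\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The Green function and basic notation}

The Laplacian and its quadratic form are
\[
  (Lf)(x)=\sum_{y\sim x}\bigl(f(x)-f(y)\bigr),\qquad
  \cE(f,g)=\sum_{\{x,y\}:\,x\sim y}\bigl(f(x)-f(y)\bigr)\bigl(g(x)-g(y)\bigr),
\]
and \(\cE(f)=\cE(f,f)\). Writing \(\deg\) also for multiplication by the degree, we have \(L=\deg^{1/2}(I-A)\deg^{1/2}\).

Unimodularity means that the mass transport principle holds:
\begin{equation}\label{eq:MTP}
  \EE\sum_x\Phi(o,x)=\EE\sum_x\Phi(x,o)
\end{equation}
for every nonnegative measurable function \(\Phi\) of the isomorphism class of the doubly rooted graph. It remains valid if \(\Phi\) also depends on independent identically distributed marks on the vertices \cite{AL}. In setting (F), \eqref{eq:MTP} is an exchange of two finite sums.

Suppose that \(0<\gamma\leq1\) and \(0<\theta\leq\gamma/2\). We set
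\begin{equation}\label{eq:parameters}
  \eps=\gamma-\theta\in[\gamma/2,\gamma],\qquad z=\rho+\theta=1-\eps,\qquad
  H=L-\eps\deg=\deg^{1/2}(z-A)\deg^{1/2}.
\end{equation}
Then \(0<z<1\) and \(\|H\|\leq2D\). The spectrum of \(A\) lies in \([-1,\rho]\cup\{1\}\), so its distance from \(z\) is at least \(\theta\). Hence \(H\) is invertible. Let \(G(x,y)\) be the symmetric kernel of \(H^{-1}\), and let \(G_s=G(\cdot,s)\). We have
\begin{equation}\label{eq:green-equation}
  z\deg(x)G_s(x)=\delta_s(x)+\sum_{y\sim x}G_s(y),
  \qquad \|G_s\|\leq\frac1\theta .
\end{equation}
Since \(H^{-1}=\deg^{-1/2}(z-A)^{-1}\deg^{-1/2}\), the spectral theorem gives
\begin{equation}\label{eq:green-moments}
  \EE\bigl[\deg(o)G(o,o)\bigr]=\int\frac{d\mu(\lambda)}{z-\lambda},
  \qquad
  \EE\|G_o\|^2\leq\int\frac{d\mu(\lambda)}{(z-\lambda)^2}.
\end{equation}

\subsection{Estimates for level sets}

Let \(f\in\ell^2(V)\) have maximum \(M>0\), and suppose that the finite set \(B=\{f>M/2\}\) is not all of \(V\). A shortest path from a maximum point to \(V\setminus B\) has at most \(|B|\) edges. The Cauchy--Schwarz inequality along this path gives
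\begin{equation}\label{eq:path}
  \cE\bigl((f-M/2)_+\bigr)\geq\frac{M^2}{4|B|}.
\end{equation}

The first entry of the minimum in \eqref{eq:main} is a known bound; see \cite{LOG}. We include its short proof.

\begin{lemma}\label{lem:one-dimensional}
In settings \textup{(I)} and \textup{(F)}, \(\mu([\rho-\theta,\rho])\leq4D(\gamma+\theta)^{1/2}\) for all \(\theta\geq0\).
\end{lemma}

\begin{proof}
Let \(\Pi\) be the spectral projection of \(A\) onto \([\rho-\theta,\rho]\), and let \(g\) be a real unit vector in its range. Then \(f=\deg^{-1/2}g\) satisfies \(\|f\|\leq1\) and \(\cE(f)\leq\gamma+\theta\). After a change of sign, \(M=\max f=\max|f|\). The set \(B=\{f>M/2\}\) has at most \(4/M^2\) elements. It differs from \(V\), because either \(V\) is infinite or \(\sum_x\deg(x)f(x)=0\). By \eqref{eq:path}, \(M^4\leq16(\gamma+\theta)\). Therefore \(\Pi(x,x)=\sup_gg(x)^2\leq4D(\gamma+\theta)^{1/2}\) for every \(x\).
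\end{proof}

The next lemma will determine the density of the poles.

\begin{lemma}\label{lem:level}
Assume \eqref{eq:parameters}. Let \(x\in V\), and suppose that \(M=\sup_yG(x,y)\geq\eps^{-1/2}\). Then
\[
  \bigl|\{y:G(x,y)>M/2\}\bigr|\geq\frac1{4D\eps^{1/2}} .
\]
\end{lemma}

\begin{proof}
Let \(B=\{G_x>M/2\}\) and \(\varphi=(G_x-M/2)_+\). If \(V\) is finite, summing \(HG_x=\delta_x\) gives \(\sum_y\deg(y)G_x(y)=-1/\eps<0\). So \(B\neq V\) in both settings. As \(\varphi\) is a nondecreasing \(1\)-Lipschitz function of \(G_x\), \eqref{eq:path} yields
\[
  \frac{M^2}{4|B|}\leq\cE(\varphi)\leq\cE(\varphi,G_x)
  =\varphi(x)+\eps\sum_y\deg(y)\varphi(y)G_x(y)
  \leq\frac M2+\frac{\eps D|B|M^2}2 .
\]
With \(b=\eps^{1/2}|B|\), this gives \(1\leq2b+2Db^2\), and hence \(b\geq1/(4D)\).
\end{proof}

\section{Proof of Theorem~\ref{thm:infinite}}\label{sec:infinite}

We treat settings (I) and (F) together. In Subsections~\ref{sec:comparison}--\ref{sec:moments} we assume \eqref{eq:parameters} and that, almost surely,
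\begin{equation}\label{eq:P}
  \|(G_s)_-\|\leq\theta\qquad\text{for every }s\in V.
\end{equation}
In particular, \(G\geq-1\). We write \(f_s=(G_s)_+\).

\subsection{Comparison of Green functions}\label{sec:comparison}

For vertices \(s,t\) and an oriented edge \((x,y)\), define
\[
  W_{s,t}(x,y)=f_s(x)f_t(y)-f_t(x)f_s(y).
\]
If \(h=f_t\) is positive and \(v=f_s/h\), then \(W_{s,t}(x,y)=h(x)h(y)(v(x)-v(y))\). So \(W_{s,t}\) is the current of \(v\) after the ground-state transformation with \(h\). We estimate its flux across the level \(v=1\).

\begin{lemma}\label{lem:flux}
Let \(s\neq t\), and let \(\{f_s>f_t\}\subset U\subset\{f_s\geq f_t\}\). Then \(W_{s,t}(x,y)\geq0\) whenever \(x\in U\) and \(y\notin U\), and
\[
  \sum_{\substack{x\in U,\ y\notin U\\x\sim y}}W_{s,t}(x,y)\leq|G(s,t)|+4D .
\]
\end{lemma}

\begin{proof}
For \(x\in U\) and \(y\notin U\) we have \(f_s(x)\geq f_t(x)\geq0\) and \(f_t(y)\geq f_s(y)\geq0\). This gives the sign. At every vertex \(x\),
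\[
  f_t(x)(Hf_s)(x)-f_s(x)(Hf_t)(x)=\sum_{y\sim x}W_{s,t}(x,y).
\]
We sum over \(x\in U\). The sums converge absolutely because \(f_s,f_t\in\ell^2(V)\), and the edges inside \(U\) cancel by antisymmetry. Thus the flux equals \(\sum_U(f_tHf_s-f_sHf_t)\).

Now \(Hf_s=\delta_s+e_s\), where \(e_s=H(G_s)_-\) satisfies \(\|e_s\|\leq2D\theta\) by \eqref{eq:P}. The same holds for \(t\). By \eqref{eq:green-equation}, the flux is at most
\[
  f_t(s)+\|f_t\|\|e_s\|+\|f_s\|\|e_t\|\leq|G(s,t)|+4D .\qedhere
\]
\end{proof}

\subsection{The envelope of the Green functions}

Give the vertices independent marks, uniformly distributed on \([0,1]\). Let \(S\) be the set of vertices with mark at most \(\eps^{1/2}\), and define
\[
  u(x)=\sup_{s\in S}f_s(x)\in[0,1/\theta],
\]
with \(u=0\) if \(S\) is empty. If \(u(x)>0\), the supremum is attained at finitely many poles, since \(G(x,\cdot)\in\ell^2(V)\). Let \(\sigma(x)\) be the one with the smallest mark.

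Let \(\mathcal B\) be the set of oriented edges \((x,y)\) such that \(u(x)>0\), \(u(y)>0\) and \(\sigma(x)\neq\sigma(y)\). We put
\[
  W(x,y)=\begin{cases}W_{\sigma(x),\sigma(y)}(x,y),&(x,y)\in\mathcal B,\\0,&\text{otherwise}.\end{cases}
\]
We first bound the defect of \(u\) in terms of \(W\).

\begin{lemma}\label{lem:defect}
We have \(W\geq0\), and for every \(x\in V\),
\[
  -(Hu)(x)\leq C+C\sum_{y\sim x}W(x,y)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let \(y\sim x\) and \(t\in S\). By \eqref{eq:green-equation} and \(G\geq-1\), we have \(G_t(y)\leq Du(x)+D\). Hence
\begin{equation}\label{eq:harnack}
  u(y)\leq D\bigl(u(x)+1\bigr).
\end{equation}
If \(u(x)=0\), then \(-(Hu)(x)=\sum_{y\sim x}u(y)\leq D^2\).

Suppose that \(u(x)>0\), and let \(s=\sigma(x)\). Using \eqref{eq:green-equation} and \(G_s\geq f_s-1\), we get
\[
  -(Hu)(x)=\sum_{y\sim x}u(y)-z\deg(x)G_s(x)\leq D+\sum_{y\sim x}d(y),
  \qquad d(y):=u(y)-f_s(y)\geq0 .
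\]
If \((x,y)\notin\mathcal B\), then \(u(y)=0\) or \(\sigma(y)=s\), and \(d(y)=0\). If \((x,y)\in\mathcal B\) and \(t=\sigma(y)\), then
\[
  W(x,y)=u(x)u(y)-f_t(x)f_s(y)\geq u(x)d(y)\geq0 .
\]
By \eqref{eq:harnack}, \(d(y)\leq2D\) when \(u(x)\leq1\). When \(u(x)>1\), it gives \(d(y)^2\leq2Du(x)d(y)\leq2DW(x,y)\). In both cases \(d(y)\leq2D+(2DW(x,y))^{1/2}\).
\end{proof}

We now apply Lemma~\ref{lem:flux} to all pairs of poles.

\begin{lemma}\label{lem:interfaces}
We have
\[
  \EE\sum_{y\sim o}\bigl(W(o,y)-4D\bigr)_+^2\leq\eps\,\EE\|G_o\|^2 .
\]
\end{lemma}

\begin{proof}
Fix distinct \(s,t\in S\). Let \(\mathcal B_{s,t}\) consist of the edges \((x,y)\in\mathcal B\) with \(\sigma(x)=s\) and \(\sigma(y)=t\). The set \(U=\{f_s>f_t\}\cup\sigma^{-1}(s)\) is admissible in Lemma~\ref{lem:flux}, and it is disjoint from \(\sigma^{-1}(t)\). So every edge of \(\mathcal B_{s,t}\) leads from \(U\) to its complement, and \(\sum_{\mathcal B_{s,t}}W\leq|G(s,t)|+4D\). Since the terms are nonnegative,
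\[
  \sum_{\mathcal B_{s,t}}(W-4D)_+^2
  \leq\Bigl(\sum_{\mathcal B_{s,t}}(W-4D)_+\Bigr)^2
  \leq\Bigl(\sum_{\mathcal B_{s,t}}W-4D\Bigr)_+^2\leq G(s,t)^2 .
\]
Let each vertex \(x\) with \(u(x)>0\) send the mass \(\sum_{y\sim x}(W(x,y)-4D)_+^2\) to \(\sigma(x)\). The root then receives at most
\[
  \sum_{t\neq o}\mathbf 1_{\{o,t\in S\}}\,G(o,t)^2 .
\]
Given the rooted graph, two distinct vertices both belong to \(S\) with probability \(\eps\). The claim follows from \eqref{eq:MTP}.
\end{proof}

\subsection{The estimate for the spectral measure}\label{sec:moments}

\begin{proposition}\label{prop:core}
Assume \eqref{eq:parameters} and \eqref{eq:P}. In setting \textup{(F)}, assume also that \(n\geq\theta^{-2}\). Then
\[
  \mu([\rho-\theta,\rho])\leq C\gamma^{-1}\theta^{2/3}.
\]
\end{proposition}

\begin{proof}
Since \(u\) is bounded, \eqref{eq:MTP} gives \(\EE(Lu)(o)=0\). Hence
\[
  \eps\,\EE u(o)\leq\eps\,\EE[\deg(o)u(o)]=-\EE(Hu)(o).
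\]
We have \(W^{1/2}\leq(4D)^{1/2}+(W-4D)_+^{1/2}\). So Lemma~\ref{lem:defect}, H\"older's inequality and Lemma~\ref{lem:interfaces} yield
\begin{equation}\label{eq:u-upper}
  \eps\,\EE u(o)\leq C+C\bigl(\eps\,\EE\|G_o\|^2\bigr)^{1/4}.
\end{equation}

Next we compare \(u(o)\) with \(G(o,o)\). Condition on the rooted graph, and let \(M=\sup_yG(o,y)\geq G(o,o)\). If \(M\geq\eps^{-1/2}\), then by Lemma~\ref{lem:level} the set \(\{y:G(o,y)>M/2\}\) meets \(S\) with probability at least \(1-e^{-1/(4D)}\). On this event \(u(o)\geq M/2\). Therefore
\begin{equation}\label{eq:u-lower}
  \EE\,G(o,o)_+\leq\eps^{-1/2}+C\,\EE u(o).
\end{equation}

Finally, put
\[
  T=\int_{[-1,\rho]}\frac{d\mu(\lambda)}{z-\lambda}\leq\frac1\theta .
\]
The only other contribution to \eqref{eq:green-moments} comes from the atom of mass \(1/n\) at \(1\) in setting (F). There \(n\eps^2\geq n\theta^2\geq1\). So in both settings
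\[
  T\leq D\,\EE\,G(o,o)_++1,\qquad \EE\|G_o\|^2\leq\frac T\theta+1 .
\]
Together with \eqref{eq:u-upper} and \eqref{eq:u-lower}, this gives
\[
  \eps T\leq C+C\Bigl(\frac{\eps T}{\theta}\Bigr)^{1/4},
\]
and hence \(\eps T\leq C\theta^{-1/3}\). It remains to note that \(\mu([\rho-\theta,\rho])\leq2\theta T\) and \(\eps\geq\gamma/2\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
By Lemma~\ref{lem:one-dimensional}, we need only bound the mass by \(C\gamma^{-1}\theta^{2/3}\) when \(\gamma>0\). If \(\theta>\gamma/2\), then \(\gamma^{-1}\theta^{2/3}\geq1/2\) and the bound is trivial. If \(\theta\leq\gamma/2\), then \(z>\|A\|\) almost surely, and the Neumann series shows that \(G\geq0\). Thus \eqref{eq:P} holds, and Proposition~\ref{prop:core} gives \eqref{eq:main}.

For the last assertion, use the first entry of the minimum if \(\gamma\leq\theta^{4/9}\), and the second entry otherwise.
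\end{proof}

\section{Finite graphs and the multiplicity of the second eigenvalue}\label{sec:finite}

In this section we verify \eqref{eq:P} in setting (F). Write
\[
  \vol=\sum_x\deg(x)\geq n,\qquad \bar f=\frac1{\vol}\sum_x\deg(x)f(x),\qquad
  |f|_p=\Bigl(\sum_x\deg(x)|f(x)|^p\Bigr)^{1/p}.
\]
By the definition of \(\gamma\),
\begin{equation}\label{eq:poincare}
  \cE(f)+\gamma\vol\bar f^{\,2}\geq\gamma|f|_2^2 .
\end{equation}

\subsection{A positive substitute for the Green function}

\begin{lemma}\label{lem:positive}
Assume \eqref{eq:parameters}, and let \(\alpha=\frac12(\theta/\gamma)^{1/2}\). Then, for every \(s\in V\),
\[
  \|(G_s)_-\|\leq2\theta^{-2}n^{-\alpha/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:poincare}, the quadratic form \(q(f)=\langle f,Hf\rangle+\gamma\vol\bar f^{\,2}\) satisfies \(q(f)\geq\theta|f|_2^2\). Hence \(\frac12q(f)-f(s)\) has a minimizer \(f\) on the cone of nonnegative functions. The optimality conditions are
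\begin{equation}\label{eq:KKT}
  Hf+\gamma\bar f\deg\geq\delta_s,\qquad\text{with equality where }f>0 .
\end{equation}
Let \(e=\delta_s-Hf\). Where \(f(x)=0\), we have \(e(x)=\delta_s(x)+\sum_{y\sim x}f(y)\geq0\). With \eqref{eq:KKT}, this shows that
\begin{equation}\label{eq:error}
  0\leq e\leq\gamma\bar f\deg\qquad\text{on }V .
\end{equation}

We next estimate the decay of \(f\). Let \(p=2/(1+\alpha)\in(1,2)\) and \(F=f^{p/2}\). Multiplying \eqref{eq:KKT} by \(f^{p-1}\) and summing, we obtain
\begin{equation}\label{eq:tested}
  \cE(f,f^{p-1})+\gamma\bar f\sum_x\deg(x)f(x)^{p-1}-\eps|f|_p^p=f(s)^{p-1}.
\end{equation}
For \(a\geq b\geq0\), the Cauchy--Schwarz inequality applied to \(\int_b^at^{p/2-1}\,dt\) gives the Stroock--Varopoulos inequality (see \cite{Var})
\[
  (a-b)(a^{p-1}-b^{p-1})\geq\frac{4(p-1)}{p^2}(a^{p/2}-b^{p/2})^2 .
\]
Here \(4(p-1)/p^2=1-\alpha^2\). So the first term in \eqref{eq:tested} is at least \((1-\alpha^2)\cE(F)\). The second term is at least \(\gamma\vol\bar F^2\), again by the Cauchy--Schwarz inequality. Applying \eqref{eq:poincare} to \(F\), we find
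\[
  \tfrac34\theta|f|_p^p=\bigl((1-\alpha^2)\gamma-\eps\bigr)|F|_2^2\leq f(s)^{p-1}\leq|f|_p^{p-1}.
\]
Thus \(|f|_p\leq2/\theta\), and H\"older's inequality gives \(\bar f\leq2\theta^{-1}\vol^{-1/p}\).

Since \(1/p-1/2=\alpha/2\) and \(\gamma\leq1\), \eqref{eq:error} now implies
\[
  \|\deg^{-1/2}e\|\leq\bar f\vol^{1/2}\leq2\theta^{-1}n^{-\alpha/2}.
\]
Finally, \(G_s-f=\deg^{-1/2}(z-A)^{-1}\deg^{-1/2}e\) and \(f\geq0\). Therefore
\[
  \|(G_s)_-\|\leq\|G_s-f\|\leq2\theta^{-2}n^{-\alpha/2}.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:finite} and Corollary~\ref{cor:multiplicity}}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
For bounded \(n\), the minimum in \eqref{eq:finite} is bounded away from zero. So we may assume that \(n\geq16\) and \(n>D+1\). The graph then has two nonadjacent vertices, and eigenvalue interlacing gives \(\rho\geq0\), that is, \(\gamma\leq1\). Put
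\[
  \theta'=\theta+64^2\gamma\omega_n^2 .
\]
If \(\theta'>\gamma/2\), the second entry in \eqref{eq:finite} is at least \(c\). If \(\theta'\leq\gamma/2\) and \(\gamma\leq\omega_n^{8/5}\), it is at least \(\gamma^{-1/3}\omega_n^{4/3}\geq\gamma^{1/2}\geq c(\gamma+\theta)^{1/2}\). In these two cases \eqref{eq:finite} follows from Lemma~\ref{lem:one-dimensional}.

In the remaining case, \((\log n)^{-4}\leq\theta'\leq\gamma/2\), and
\[
  (\theta'/\gamma)^{1/2}\log n\geq64\log\log n\geq16\log(1/\theta').
\]
With \(\alpha=\frac12(\theta'/\gamma)^{1/2}\), this says that \(n^{-\alpha/2}\leq(\theta')^4\). In particular, \(n\geq(\theta')^{-2}\). By Lemma~\ref{lem:positive}, the Green function with parameter \(\theta'\) satisfies \(\|(G_s)_-\|\leq2(\theta')^2\leq\theta'\). Proposition~\ref{prop:core} therefore gives
\[
  \mu([\rho-\theta,\rho])\leq\mu([\rho-\theta',\rho])\leq C\gamma^{-1}(\theta')^{2/3}.
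\]
Together with Lemma~\ref{lem:one-dimensional}, this proves \eqref{eq:finite}.

For the last assertion, use the first entry if \(\gamma\leq\max\{\theta^{4/9},\omega_n^{8/5}\}\). Otherwise the second entry is at most
\[
  \gamma^{-1}\theta^{2/3}+\gamma^{-1/3}\omega_n^{4/3}\leq\theta^{2/9}+\omega_n^{4/5}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multiplicity}]
The multiplicity is \(n\mu(\{\rho\})\). Take \(\theta=0\) in both assertions of Theorem~\ref{thm:finite}.
\end{proof}

\section{Optimality of the exponents}\label{sec:sharp}

We first construct irregular graphs and study their Laplacians \(L\). They are made regular at the end. Related graphs, in which trees are glued to paths or to expanders, appear in \cite{MRS,AGS}. Two results on random graphs are needed.

\begin{enumerate}[label=(R\arabic*),leftmargin=3em,itemsep=2pt]
\item For all large \(N\), there is a simple \(4\)-regular graph with \(N\) vertices whose second adjacency eigenvalue is at most \(18/5\). Since \(2\sqrt3<18/5\), this follows from Friedman's theorem \cite{Friedman}.
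\item Let \(X\) be a finite connected graph, and let \(X_m\) be its random \(m\)-fold lift, defined by independent uniform permutations on the edges. The Laplacian spectrum of \(X_m\) consists of that of \(X\) and of the \emph{new} eigenvalues, whose eigenfunctions sum to zero over each fibre. As \(m\to\infty\), the set of new eigenvalues converges in probability, in the Hausdorff distance, to the Laplacian spectrum of the universal cover of \(X\). This is the theorem of Bordenave and Collins \cite{BC}, applied with the degree matrix of \(X\) as the constant coefficient.
\end{enumerate}
We also use the standard fact that \(X_m\) converges locally, in probability, to the universal cover, rooted above a uniform vertex of \(X\). This implies weak convergence of the spectral measures.

\subsection{The construction}

Let \(\ell\) and \(r\) be integers with \(\ell\geq\ell_0\) and \(4^r\geq\ell\), where \(\ell_0\) is a large absolute constant. Take the ball of radius \(r\) in the \(5\)-regular tree. Join its \(5\cdot4^{r-1}\) leaves by a graph as in (R1), and attach a path with \(\ell\) new vertices to its centre. Call the resulting graph \(X\). It has at most \(3\cdot4^r\) vertices.

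The universal cover \(\widetilde X\) is the \(5\)-regular tree \(\mathbb T\), with a path of \(\ell\) vertices attached to each point of the set \(S\subset\mathbb T\) of preimages of the centre. A non-backtracking closed walk from the centre must use an edge between two leaves. Hence
\begin{equation}\label{eq:separated}
  \operatorname{dist}(s,t)\geq2r+1\qquad\text{for distinct }s,t\in S .
\end{equation}
Let \(E_*\) be the bottom of the spectrum of \(L\) on \(\widetilde X\).

We start with a single attached path. For \(0\leq E\leq1/10\), let \(\xi=\xi(E)\) be the smaller root of \(4\xi+\xi^{-1}=5-E\). Substitution shows that
\begin{equation}\label{eq:xi}
  \tfrac14\leq\xi\leq\tfrac14(1+E).
\end{equation}
The Laplacian \(L_{\mathbb T}\) of the tree satisfies \(L_{\mathbb T}\geq1\), and the kernel of \((L_{\mathbb T}-E)^{-1}\) is
\begin{equation}\label{eq:tree-green}
  g(E)\,\xi^{\operatorname{dist}(x,y)},\qquad g(E)^{-1}=\xi^{-1}-\xi\in[3,4].
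\end{equation}

Number the vertices of a path by \(0,1,\dots,\ell\), where \(0\) is the point of attachment. Put \(\ell'=\ell+\frac12\). For \(0<k<\pi/(2\ell')\), define
\[
  E(k)=2-2\cos k,\qquad \psi_j=\frac{\cos(k(\ell'-j))}{\cos(k\ell')},\qquad
  \Lambda(k)=\psi_1-1=\frac{2\sin(k/2)\sin(k\ell)}{\cos(k\ell')} .
\]
Then \(\psi>0\), \(\psi_0=1\), and \(L\psi=E(k)\psi\) at the vertices \(1,\dots,\ell\). The ground-state transformation gives, for every function \(f\) on the path,
\begin{equation}\label{eq:path-form}
  \sum_{j=1}^\ell\bigl((f_j-f_{j-1})^2-E(k)f_j^2\bigr)+\Lambda(k)f_0^2
  =\sum_{j=1}^\ell\psi_j\psi_{j-1}\Bigl(\frac{f_j}{\psi_j}-\frac{f_{j-1}}{\psi_{j-1}}\Bigr)^2\geq0 .
\end{equation}

The function \(\Lambda\) increases from \(0\) to \(\infty\). So there is \(k_0\) with \(\Lambda(k_0)g(E_0)=1\), where \(E_0=E(k_0)\). Since \(\Lambda(k_0)\geq3\), we have
\begin{equation}\label{eq:k0}
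  \cos(k_0\ell')\leq\frac{k_0}3\leq\frac1\ell,\qquad
  \frac\pi3\leq k_0\ell'<\frac\pi2,\qquad E_0\leq\frac{\pi^2}{4\ell^2}.
\end{equation}
From now on \(\xi=\xi(E_0)\), and
\[
  \beta=\tfrac18e^{5/\ell^2},\qquad \eta=16\beta^r .
\]
If \(\ell_0\) is large enough, then \(\eta\leq1/10\).

\subsection{The interaction between the paths}

\begin{lemma}\label{lem:schur}
The operator \(J\) on \(\ell^2(S)\) with entries \(J(s,t)=\xi^{\operatorname{dist}(s,t)}\mathbf 1_{\{s\neq t\}}\) satisfies \(\|J\|\leq\eta\).
\end{lemma}

\begin{proof}
Orient \(\mathbb T\) towards an end, so that each vertex has one parent and four children. Choose \(h>0\) on \(\mathbb T\) such that \(h\) is multiplied by \(4^{1/4}\) in passing from a vertex to its parent. Fix \(s\in S\), and consider the points \(t\in S\) that are reached from \(s\) by a geodesic with \(i\) steps up followed by \(j\) steps down. They satisfy \(h(t)/h(s)=4^{(i-j)/4}\). They all lie \(j\) levels below one vertex, and by \eqref{eq:separated} their \(r\)-th ancestors are distinct. So there are at most \(4^{(j-r)_+}\) of them.

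Writing \(m=i+j>2r\), we obtain
\[
  \frac{(Jh)(s)}{h(s)}\leq\sum_{m>2r}\xi^m\sum_{j=0}^m4^{(m-2j)/4+(j-r)_+}
  \leq\sum_{m>2r}\xi^m\bigl(2\cdot4^{m/4}+2\cdot4^{3m/4-r}\bigr)
  \leq4^{1-r}\sum_{m>2r}(4^{3/4}\xi)^m .
\]
By \eqref{eq:xi}, \(4^{3/4}\xi<4/5\). So the last expression is at most
\[
  16\cdot2^r\xi^{2r}\leq16\cdot8^{-r}(1+E_0)^{2r}\leq\eta,
\]
where we used \eqref{eq:xi} and \eqref{eq:k0}. The Schur test gives the claim.
\end{proof}

We can now locate the bottom of the spectrum and bound the mass near it. Let \(\nu\) be the expected spectral measure of \(L\) on \(\widetilde X\), and put
\[
  w=700\,\eta\,\ell^{-3}.
\]

\begin{lemma}\label{lem:band}
We have \(\dfrac1{10\ell^2}\leq E_*\leq\dfrac3{\ell^2}\) and \(\nu([E_*,E_*+w])\geq\dfrac{4^{-r}}6\).
\end{lemma}

\begin{proof}
We first bound \(E_*\) from below. Let \(k=k_0-2\eta/\ell^2\). By \eqref{eq:k0}, \(k\ell'\geq\pi/6\) and
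\[
  \cos(k\ell')\geq\cos(k_0\ell')+\eta/\ell\geq(1+\eta)\cos(k_0\ell').
\]
The numerator of \(\Lambda\) is increasing, so \(\Lambda(k)\leq\Lambda(k_0)/(1+\eta)\). By \eqref{eq:tree-green} and Lemma~\ref{lem:schur}, the compression of \((L_{\mathbb T}-E_0)^{-1}\) to \(S\) has norm at most \((1+\eta)g(E_0)\). By duality, every \(f\in\ell^2(\mathbb T)\) satisfies
\[
  \langle f,(L_{\mathbb T}-E(k))f\rangle\geq\langle f,(L_{\mathbb T}-E_0)f\rangle
  \geq\frac1{(1+\eta)g(E_0)}\sum_{s\in S}f(s)^2\geq\Lambda(k)\sum_{s\in S}f(s)^2 .
\]
Adding \eqref{eq:path-form} for all the paths gives \(L\geq E(k)\) on \(\widetilde X\). Therefore
\begin{equation}\label{eq:bottom}
  E_*\geq E(k)\geq\frac1{10\ell^2},\qquad E_0-E_*\leq2k_0(k_0-k)\leq\frac{7\eta}{\ell^3}=\frac w{100}.
\end{equation}

Next we construct a test function. Fix \(s\in S\), and let \(Q\) be the set of the \(\ell\) path vertices attached to \(s\). Let \(\varphi=\xi^{\operatorname{dist}(\cdot,s)}\) on \(\mathbb T\), and let \(\varphi=\psi\) on \(Q\), with \(k=k_0\). On every other path, let \(\varphi\) be equal to its value at the point of attachment. By the choice of \(k_0\), the restriction of \(\varphi\) to the graph \(\mathbb T\cup Q\) is an eigenfunction with eigenvalue \(E_0\). The other paths carry no energy. Hence
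\begin{equation}\label{eq:trial}
  \cE(\varphi)\leq E_0\|\varphi\|^2,
\end{equation}
and in particular \(E_*\leq E_0\leq3/\ell^2\).

By \eqref{eq:k0}, \(\psi_j\geq\ell/\sqrt2\) for \(\ell'/2\leq j\leq\ell\). So \(\|\varphi\mathbf 1_Q\|^2\geq\ell^3/4\), while \(\|\varphi\mathbf 1_{Q^c}\|^2\leq C\ell\). For large \(\ell_0\), it follows that \(\|\varphi\mathbf 1_{Q^c}\|\leq\|\varphi\|/10\).

Let \(\Pi\) be the spectral projection of \(L\) onto \([E_*,E_*+w]\). By \eqref{eq:bottom}, \eqref{eq:trial} and Markov's inequality, \(\|\varphi-\Pi\varphi\|\leq\|\varphi\|/10\). Hence \(\|\Pi(\varphi\mathbf 1_Q)\|\geq\frac45\|\varphi\|\). The Hilbert--Schmidt norm dominates the operator norm, so
\[
  \sum_{x\in Q}\Pi(x,x)\geq\|\Pi\mathbf 1_Q\|^2\geq\frac12 .
\]
The vertices of \(Q\) lie above distinct vertices of \(X\). Thus \(\nu([E_*,E_*+w])\geq1/(2|X|)\geq4^{-r}/6\).
\end{proof}

\subsection{Finite and regular examples}

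To use (R2), we must also control the eigenvalues of \(X\) itself.

\begin{lemma}\label{lem:base}
The second smallest eigenvalue of \(L\) on \(X\) is at least \(E_*\).
\end{lemma}

\begin{proof}
Call a function on \(X\) radial if it is constant on each level of the ball; its values on the path are arbitrary. The leaves are joined by a regular graph. So \(L\) preserves the space of radial functions, and also its orthogonal complement.

Every two-dimensional space of radial functions contains a nonzero function that vanishes on the leaves. Such a function can be lifted to one sheet of \(\widetilde X\) without changing its norm or its energy. By the min-max principle, the second radial eigenvalue is at least \(E_*\).

A function \(f\) in the orthogonal complement vanishes at the centre and on the path, and it sums to zero over the leaves. By (R1), the edges between leaves contribute at least \(\frac25\sum_{\text{leaves}}f^2\) to \(\cE(f)\). On an edge from a vertex \(x\) to its child \(y\) we use reciprocal edge weights, as in \cite[Appendix~A.1]{JS}:
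\[
  (f(x)-f(y))^2\geq\tfrac15f(x)^2-\tfrac14f(y)^2 .
\]
An interior vertex other than the centre receives the coefficient \(\frac45-\frac14\), and a leaf receives \(\frac25-\frac14\). Hence \(\cE(f)\geq\frac3{20}\|f\|^2\geq E_*\|f\|^2\).
\end{proof}

\begin{proposition}\label{prop:examples}
Let \(\ell\geq\ell_0\) and \(4^r\geq\ell\). There is an infinite \(8\)-regular unimodular random graph, and there are arbitrarily large finite \(8\)-regular graphs, such that
\[
  \frac1{100\ell^2}\leq\gamma\leq\frac1{\ell^2}
  \qquad\text{and}\qquad
  \mu([\rho-w,\rho])\geq\frac{4^{-r}}{100}.
\]
\end{proposition}

\begin{proof}
By (R2) and Lemma~\ref{lem:base}, there is a sequence of lifts \(X_m\) that converges locally to \(\widetilde X\) and whose second smallest Laplacian eigenvalues \(E_m\) tend to \(E_*\). In particular, \(X_m\) is connected for large \(m\). Apply weak convergence to the open interval \((E_*/2,E_*+2w)\). By Lemma~\ref{lem:band}, for large \(m\) at least a proportion \(4^{-r}/12\) of the eigenvalues of \(X_m\) lie in \([E_m,E_m+3w]\).

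Let \(Y\) be \(\widetilde X\) or \(X_m\). Its degrees belong to \(\{1,2,5,6\}\). Define a graph \(\widehat Y\) on \(Y\times\{1,\dots,8\}\) as follows. Join \((x,i)\) to \((y,i)\) whenever \(x\sim y\). On the fibre over \(x\), place a graph of degree \(8-\deg(x)\): the complete graph, the complete graph minus a perfect matching, the cube, or the cycle, respectively. Then \(\widehat Y\) is simple, connected and \(8\)-regular.

On functions that are constant on the fibres, the Laplacian \(\widehat L\) of \(\widehat Y\) acts as the Laplacian of \(Y\). On the orthogonal complement \(\widehat L\geq1/2\), because each of the four fibre graphs has spectral gap at least \(2-\sqrt2\). So on \([0,1/2)\) the two Laplacians have the same spectrum, and the spectral measure of \(\widehat Y\) is \(1/8\) times that of \(Y\).

The normalized adjacency operator of \(\widehat Y\) is \(I-\widehat L/8\). Hence \(\gamma=E_*/8\) or \(\gamma=E_m/8\), and the stated bounds follow from Lemma~\ref{lem:band} and the first paragraph. The infinite graph is unimodular, since it is a local limit of the finite ones.
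\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let \(\ell=\lfloor(100\gamma_0)^{-1/2}\rfloor\). If \(c_0\) is small, then \(\ell\geq\ell_0\), and the graphs of Proposition~\ref{prop:examples} satisfy \(\gamma_0\leq\gamma\leq400\gamma_0\). We have \(w=C_1\ell^{-3}\beta^r\) with \(C_1=11200\). Let \(r\) be the least integer such that \(4^r\geq\ell\) and \(w\leq\theta\). Then
\[
  \mu([\rho-\theta,\rho])\geq\frac{4^{-r}}{100}.
\]
If \(4^{r-1}<\ell\), then \(4^{-r}\geq1/(4\ell)\geq\gamma_0^{1/2}\). Otherwise, the minimality of \(r\) gives \(\beta^{r-1}>\theta\ell^3/C_1\). Now \(1/4=\beta^\kappa\), where
\[
  \kappa=\frac{\log4}{\log8-5\ell^{-2}}\in\Bigl[\frac23,\ \frac23+\frac2{\ell^2}\Bigr].
\]
Therefore
\[
  4^{-r}\geq\frac14\Bigl(\frac{\theta\ell^3}{C_1}\Bigr)^{\kappa}
  \geq\frac{\ell^2\theta^{2/3+2/\ell^2}}{4C_1}.
\]
Since \(\ell^{-2}\leq400\gamma_0\), both cases give the required lower bound.
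\end{proof}

\end{document}
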